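\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\XX}{\mathcal X}
\newcommand{\NN}{\mathcal N}
\newcommand{\pp}{\mathbb P}
\newcommand{\bd}{\mathbf d}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{proposition*}{Proposition}
\newtheorem*{lemma*}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{theorem}{subsection}

\begin{document}
\title[Smooth limits]{Smooth limits of complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subseteq\pp^{n+c}$ be a smooth variety of dimension $n$ over an algebraically closed field of any
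characteristic. We show that for every $K$ there is a constant $C$ with the following property: if $n\ge Cc$ and
$X$ is a flat limit of complete intersections of type $(d_1,\dots,d_c)$ with $\sum d_i\le Kn$, then $X$ is a
complete intersection. In particular, in this range the complete intersection locus of a smooth family is both
open and closed. We also show that in the same range a smooth variety with the Hilbert function of a complete
intersection is a complete intersection. A further application is a splitting theorem for limits of split vector
bundles.
\end{abstract}
\maketitle

\section*{introduction}

It is a classical fact, see Sernesi \cite{Se}, that small embedded deformations of a complete intersection are
complete intersections. That is, if $\XX\subseteq\pp^N_S$ is a flat family of subschemes of dimension $n\ge1$ and
codimension $c$ over a Noetherian scheme $S$, then for every $\bd=(d_1,\dots,d_c)$ the locus:
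$$U_\bd(\XX)=\{s\in S\mid \XX_s \mbox{ is a complete intersection of type } \bd\}$$
is open in $S$. This locus need not be closed, even if all fibers are smooth. For smooth curves in $\pp^3$ the
question of its closedness goes back to Koll\'ar and Peskine, see \cite{EH}, and Mohan Kumar \cite{MK} has given a
negative answer in positive characteristic. In small codimension a positive answer is expected. Hartshorne's
conjecture \cite{Ha} implies that $U_\bd(\XX)$ is closed for all smooth complex families with $n>2c$.

For $c\ge3$ the known cases of the conjecture that apply to such limits require the dimension to be large compared
to the degree $d_1\cdots d_c$. Results of this kind are due to Hartshorne \cite{Ha}, to Barth and Van de Ven
\cite{Ba}, and to Erman, Sam and Snowden \cite{ESS}. The strongest one we know is a recent theorem of Fedorov
\cite{Fe}, valid in every characteristic, whose hypothesis reads:
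$$d_1\cdots d_c\le n-1\,.$$
The criteria of Bertram, Ein and Lazarsfeld \cite{BEL} and of Ionescu and Russo \cite{IR} assume a bound on the
degrees of the defining equations, and these degrees may go up in the limit. For $c=2$ considerably more is known,
see \cite{Ra} and \cite{MOS}.

In this paper we replace the product of the degrees by their sum, and we allow any multiple of $n$ as a bound. We
prove that for every $K$ there is a constant $C=C(K)$ so that $U_\bd(\XX)$ is closed for all smooth families with:
$$n\ge Cc\qquad\mbox{and}\qquad d_1+\dots+d_c\le Kn\,.$$
The constant depends neither on the codimension nor on the base, which may have positive or mixed characteristic.
For $c$ equations of a fixed degree $d$ the required dimension is thus linear in $c$, instead of $d^c$. For $K\ge2$
the range contains varieties of general type. We do not reach the full statement predicted by Hartshorne's
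conjecture: the restriction on the degrees remains, and our constant $C(K)$, although computable, is extremely
large.

The equations of the limit $X$ are constructed one at a time, by the induction which Fedorov uses in
\cite[Sections 3 and 4]{Fe}. At each step one has to show that the differential of the new equation vanishes
nowhere on $X$. In \cite{Fe} this is derived from the Fano property of the flag bundle of the normal bundle, which
is not available in our range. We use two facts instead. First, if a nonzero section of a vector bundle of small
rank has a zero, then it becomes divisible by a linear form on a subvariety of small codimension. Second, such a
division can be repeated only a bounded number of times, since otherwise the recurrence given by the Chern
polynomial contradicts an inequality between Segre numbers. The first fact is in the spirit of the arguments with
lines through a point in \cite{Ba} and \cite{Ra}. The positivity of Segre numbers is a familiar tool in codimension
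two, see \cite{MOS}.

The sections are arranged as follows:

In the first section we collect some facts on Chern classes. The main point is that the Hilbert polynomial of a
complete intersection determines the Chern classes of the normal bundle.

The second section gives a lower bound for the degree of a line bundle which receives a nonzero map from certain
subbundles of a globally generated bundle. The bound is off by a constant depending only on $K$. This is the main
estimate of the paper. In Section 3 we remove the constant for varieties of small codimension.

In Section 4 we deduce a criterion for complete intersections in terms of the Hilbert function. In the last section
this criterion is applied to smooth families, and we obtain a similar result for limits of split vector bundles.

\section{basic facts}

Up to the last section we work over an algebraically closed field of arbitrary characteristic. A {\it variety} is
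an integral projective scheme. For a vector bundle $E$ we let $\pp(E)$ denote the bundle of its one-dimensional
quotients. Our reference for Chern classes and intersection numbers is \cite{Fu}.

A {\it type} is a sequence $\bd=(d_1,\dots,d_c)$ of integers with $c\ge1$ and $1\le d_1\le\dots\le d_c$. For
$X\subseteq\pp^N$ we write $H_X$ for the Hilbert function of the homogeneous coordinate ring. The Hilbert function
of a complete intersection of type $\bd$ in $\pp^N$ is denoted by $H_\bd$, so that:
$$\sum_{t\ge0}H_\bd(t)z^t=\frac{(1-z^{d_1})\cdots(1-z^{d_c})}{(1-z)^{N+1}}\,.$$

\subsection{General remarks}
We start with some terminology for bundles which have the Chern classes of a direct sum of powers of one line
bundle.

\begin{definition}
Let $L$ be a line bundle on a variety $W$, put $h=c_1(L)$, and let $E$ be a vector bundle of rank $c$ on $W$. We
say that the integers $\mu_1\le\dots\le\mu_c$ are the {\it roots} of $E$ with respect to $L$ if for all $k$ and all
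subvarieties $V\subseteq W$ of dimension $k$:
$$\int_Vc_k(E)=e_k(\mu_1,\dots,\mu_c)\int_Vh^k,$$
where $e_k$ is the $k$th elementary symmetric function. In this case a {\it partial splitting of length $j$} is a
surjection:
$$E\longrightarrow L^{\mu_1}\oplus\dots\oplus L^{\mu_j}.$$
For $0\le i\le j$ we then let $E_i$ denote the kernel of the map onto the first $i$ summands.
\end{definition}

By the projection formula the roots are preserved under pullback, and $c(E)$ may be replaced by
$\prod(1+\mu_ih)$ in every intersection number. By the Whitney formula $E_j$ has the roots
$\mu_{j+1},\dots,\mu_c$.

If the characteristic is $p>0$ and $q=p^e$, then $E^{(q)}$ denotes the pullback of $E$ under the $e$th power of the
absolute Frobenius. In characteristic zero we allow only $q=1$, and $E^{(1)}=E$. The splitting principle gives
$c_k(E^{(q)})=q^kc_k(E)$. Thus $E^{(q)}$ has the roots $q\mu_i$ with respect to $L$ and the roots $\mu_i$ with
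respect to $L^q$. A partial splitting of $E$ induces one of $E^{(q)}$, with kernel $E_j^{(q)}$. If $E$ is globally
generated, so is $E^{(q)}$.

\begin{lemma}
\label{zero} Assume that $L$ is ample, that $\dim W\ge c$, and that $E$ has the roots $\mu_1,\dots,\mu_c$. If there
is a surjection $E\to L^b$, then $b$ is one of the $\mu_i$.
\end{lemma}

\begin{proof}
The bundle $E^*\otimes L^b$ has a section without zeros. Hence its top Chern class vanishes, and
$\prod(b-\mu_i)\int_Wh^{\dim W}=0$.
\end{proof}

\begin{lemma}
\label{extend} Assume that $L$ is ample, that $\dim W\ge2$, and that $E$ has nonnegative roots and a partial
splitting of length $j$. For a line bundle $M$ on $W$ the following hold:
\begin{enumerate}[\quad\rm(1)]
\item Let $i\le j$ and suppose that $L^{\mu_l}\otimes M^{-1}$ is ample for $i<l\le j$. If $\Hom(E_j,M)\ne0$, then
there is a finite surjective morphism of varieties $\pi\colon W'\to W$ with $\Hom(\pi^*E_i,\pi^*M)\ne0$.
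\item If $E$ is globally generated and $M^{-1}$ is ample, then $\Hom(E_j,M)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) After normalization we may assume that $W$ is normal. Since $E_i/E_j$ is the direct sum of the $L^{\mu_l}$ with
$i<l\le j$, the obstruction to extending a map $E_j\to M$ to $E_i$ lies in:
$$\bigoplus_{i<l\le j}H^1(W,M\otimes L^{-\mu_l})\,.$$
In characteristic zero the first cohomology of the inverse of an ample line bundle vanishes on a normal variety of
dimension at least two \cite{Mu}. In characteristic $p$ it vanishes for all high powers of that inverse, by the
lemma of Enriques, Severi and Zariski \cite[III.7.8]{AG}. In this case the obstruction is killed by a power of the
Frobenius.

(2) Otherwise (1), applied with $i=0$, yields a nonzero map $\pi^*E\to\pi^*M$. Then $\pi^*M$ has a nonzero section,
although its inverse is ample.
\end{proof}

\subsection{The roots of the normal bundle}
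\label{normal}
If $X\subseteq\pp^N$ is a smooth variety with normal bundle $\NN$, then $\NN(-1)$ is a quotient of
$T_{\pp^N}(-1)|_X$ and is therefore globally generated.

\begin{proposition*}
Let $X\subseteq\pp^N$ be a smooth variety of dimension $n$ and codimension $c$ with $n\ge3c$. Assume that
$H_X(t)=H_\bd(t)$ for all large $t$. Then $\NN(-1)$ has the roots $d_1-1,\dots,d_c-1$ with respect to $\OO_X(1)$.
\end{proposition*}

\begin{proof}
Barth's theorem states that $H^i(\pp^N,\mathbb Q_\ell)\to H^i(X,\mathbb Q_\ell)$ is bijective for $i\le n-c$. It
follows from the hard Lefschetz theorem, see \cite[Section 2]{Ha}, and so it holds in every characteristic by
\cite{De}. Thus $c_k(\NN)=u_kh^k$ in cohomology for $0\le k\le c$. Intersecting with $h^{n-k}$ shows that the $u_k$
are rational. Write $\sum u_kz^k=\prod_{i=1}^c(1+\lambda_iz)$ with complex numbers $\lambda_i$, and put
$\theta(z)=(1-e^{-z})/z$. By Riemann-Roch, $\chi(\OO_X(t))$ is the coefficient of $z^n$ in:
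$$\deg X\cdot e^{tz}\,\theta(z)^{-N-1}\prod_{i=1}^c\theta(\lambda_iz)\,.$$
The same formula, with $d_i$ in place of $\lambda_i$, holds for a smooth complete intersection of type $\bd$. Since
the two polynomials in $t$ agree, we obtain:
$$\prod\theta(\lambda_iz)\equiv\prod\theta(d_iz)\mod z^{n+1}.$$
The series $\log\theta(z)=-z/2+\sum_{k\ge1}B_{2k}z^{2k}/(2k\,(2k)!)$ has nonzero coefficients in degree one and in
all positive even degrees. Hence $\sum\lambda_i=\sum d_i$, and $\sum\lambda_i^{2k}=\sum d_i^{2k}$ for
$1\le k\le c$. By the second set of equations we can number the $\lambda_i$ so that $\lambda_i=\pm d_i$. By the
first equation all signs are positive.
\end{proof}

\subsection{An example}
The results of the last two sections fail without a lower bound on $n/c$. A canonical curve of genus five in
$\pp^4$ has the Hilbert function $H_{(2,2,2)}$. It is a complete intersection of three quadrics unless it is
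trigonal, and in the trigonal case its three quadrics define a cubic scroll. Since the moduli space of curves is
irreducible, a trigonal canonical curve of genus five is a smooth limit of complete intersections of type $(2,2,2)$
which is not a complete intersection.

\section{A bound on maps to line bundles}

In this section $W$ is a variety of dimension $w$, the line bundle $L$ is ample and globally generated, and $E$ is
a globally generated bundle of rank $c$ with roots $0\le\mu_1\le\dots\le\mu_c$ with respect to $L$. We want to show
that for a partial splitting of length $j$ there is no nonzero map $E_j\to L^a$ once $a$ is somewhat smaller than
$\mu_{j+1}$. No embedding of $W$ is needed for this.

For a real polynomial $G=\sum g_lx^l$ and $\rho>0$ we put $\|G\|_\rho=\sum|g_l|\rho^l$. This norm is
submultiplicative.

\subsection{An inequality for Segre numbers}
\label{segre}
Let $a$ be an integer with $0\le a<\mu_c$, let $j$ be the number of indices $i$ with $\mu_i\le a$, and set:
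$$P(x)=\prod_{i\le j}(x-\mu_i)\qquad\mbox{and}\qquad P^+(x)=\prod_{i>j}(x-\mu_i)\,.$$

\begin{proposition*}
Assume that $E$ has a partial splitting of length $j$ and that there is a nonzero map $\varphi\colon E_j\to L^a$.
Then for every real polynomial $R$ of degree at most $w$ with $R\equiv1\bmod P^+$ and every $\rho>a$:
$$P(\rho)\le\|PR\|_\rho\,.$$
\end{proposition*}

\begin{proof}
The image of $\varphi$ is $\mathfrak aL^a$ for a nonzero ideal sheaf $\mathfrak a$. Let $\widetilde W$ be the
blowup of $\mathfrak a$; we omit pullbacks from the notation. On $\widetilde W$ the image of $\varphi$ is a line
bundle $Q\subseteq L^a$. Define a linear form $\psi$ on the real polynomials of degree at most $w$ by:
$$\psi(x^k)=\int_{\widetilde W}c_1(Q)^kh^{w-k}\Big/\int_Wh^w.$$
Since $E_j$ maps onto $Q$, the top Chern class of $E_j^*\otimes Q$ vanishes. Hence $\psi$ vanishes on the multiples
of $P^+$, and $\psi(R)=\psi(1)=1$.

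Let $\sigma_i$ denote the complete symmetric function of degree $i$. We claim that for $0\le i\le w$:
$$(^*)\qquad 0\le\psi\big(\sigma_i(x,\mu_1,\dots,\mu_j)\big)\le\sigma_i(a,\mu_1,\dots,\mu_j)\,.$$
Put $G=\bigoplus_{i\le j}L^{\mu_i}$. Pushing out the extension $0\to E_j\to E\to G\to0$ along $E_j\to Q$ and along
$E_j\to L^a$ gives exact sequences of vector bundles on $\widetilde W$:
$$0\to Q\to F'\to G\to0\qquad\mbox{and}\qquad 0\to L^a\to F\to G\to0\,,$$
and a map $F'\to F$ which is generically an isomorphism. The bundle $F'$ is nef because it is a quotient of $E$.
The bundle $F$ is nef because it is filtered by nef line bundles.

Let $\Gamma$ be the closure of the graph of the birational map between $\pp(F')$ and $\pp(F)$, and let $\xi'$ and
$\xi$ be the pullbacks to $\Gamma$ of the two tautological classes. The composite $F'\to F\to\OO_{\pp(F)}(1)$ kills
the kernel of $F'\to\OO_{\pp(F')}(1)$ generically, hence everywhere on $\Gamma$. It therefore induces a nonzero map
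$\OO_{\pp(F')}(1)\to\OO_{\pp(F)}(1)$, and $\xi-\xi'$ is effective. As $\xi$, $\xi'$ and $h$ are nef, the identity
$\xi^k-\xi'^k=(\xi-\xi')\sum_{l<k}\xi^l\xi'^{k-1-l}$ yields:
$$0\le\int_\Gamma\xi'^{\,i+j}h^{w-i}\le\int_\Gamma\xi^{i+j}h^{w-i}.$$
For a bundle of rank $j+1$ the $(i+j)$th power of the tautological class pushes forward to $\sigma_i$ of the Chern
roots. This proves $(^*)$.

Since $a$ and $\mu_1,\dots,\mu_j$ lie in the interval $[0,\rho)$, we have:
$$\sigma_i(a,\mu_1,\dots,\mu_j)=\sum_{l\le i}a^{i-l}\sigma_l(\mu_1,\dots,\mu_j)
\le\sum_{l\ge0}\rho^{i-l}\sigma_l(\mu_1,\dots,\mu_j)=\frac{\rho^{i+j}}{P(\rho)}\,.$$
Now write $PR=\sum g_lx^l$. The quotient in the division of $x^{i+j}$ by $P$ is $\sigma_i(x,\mu_1,\dots,\mu_j)$,
so that $R=\sum_{i=0}^wg_{i+j}\,\sigma_i(x,\mu_1,\dots,\mu_j)$. Applying $\psi$ we obtain:
$$1=\psi(R)\le\sum_{i=0}^w|g_{i+j}|\frac{\rho^{i+j}}{P(\rho)}\le\frac{\|PR\|_\rho}{P(\rho)}\,.\qedhere$$
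\end{proof}

\subsection{An interpolation lemma}
\label{interpolation}
We keep the notation $a$, $j$, $P$, $P^+$ and construct polynomials $R$ for which $\|PR\|_\rho$ is small. Put:
$$\rho=a+\tfrac13\qquad\mbox{and}\qquad\tau=a+\tfrac23\,.$$
Write $\{1,\dots,j\}$ as a disjoint union $I_0\cup I_1$, where $\mu_i>0$ for $i\in I_1$, and put
$I_2=\{j+1,\dots,c\}$.

\begin{lemma*}
For all positive integers $s$ and $M$ there is a real polynomial $R$ of degree at most $|I_0|+s(|I_1|+|I_2|+M)$ so
that $R\equiv1\bmod P^+$ and:
$$\frac{\|PR\|_\rho}{P(\rho)}\le\Big(\frac\rho\tau\Big)^{sM}
\prod_{i\in I_0}\frac{\rho^2+\mu_i^2}{\rho^2-\mu_i^2}\;
\prod_{i\in I_1}\frac{\rho^s+\mu_i^s}{\rho^s-\mu_i^s}\;
\prod_{i\in I_2}\frac{\mu_i^s+\tau^s}{\mu_i^s-\tau^s}\,.$$
\end{lemma*}

\begin{proof}
Consider the polynomial with nonnegative coefficients:
$$A(x)=\prod_{i\in I_0}(x+\mu_i)\prod_{i\in I_1}\frac{x^s-\mu_i^s}{x-\mu_i}$$
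and the function $g(y)=y^{-M}/A(y^{1/s})$ on $(0,\infty)$. We claim that $g$ is completely monotone, that is,
$(-1)^lg^{(l)}\ge0$ for all $l\ge0$. By the Leibniz rule it suffices to check this for each factor. It is clear for
$y^{-M}$. For $1/(y^{1/s}+\mu)$ it follows from the chain rule, since $1/(x+\mu)$ and the derivative of $y^{1/s}$
are completely monotone. For the remaining factors it follows from:
$$\frac{y^{1/s}-\mu}{y-\mu^s}=\frac1s\int_0^1\big(uy+(1-u)\mu^s\big)^{1/s-1}du\,.$$

Put $r=c-j$ and $y_i=\mu_{j+i}^s$ for $1\le i\le r$. Let $B$ be the polynomial of degree less than $r$ which
interpolates $g$ at $y_1,\dots,y_r$, counted with multiplicity. Define:
$$R(x)=A(x)\,x^{sM}B(x^s)\,.$$
Its degree is bounded as required. For $x>0$ we have $R(x)-1=A(x)x^{sM}(B-g)(x^s)$, and therefore $P^+$ divides
$R-1$.

Newton's interpolation formula reads:
$$B(y)=\sum_{l=0}^{r-1}\gamma_l\prod_{i=1}^l(y_i-y)\qquad\mbox{with}\qquad
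\gamma_l=(-1)^lg[y_1,\dots,y_{l+1}]\,.$$
A divided difference of order $l$ is a value of $g^{(l)}/l!$, so that $\gamma_l\ge0$. Put $y_0=\tau^s$. Then
$\rho^s<y_0<y_i$ for all $i\ge1$, and for the same reason:
$$g(y_0)-B(y_0)=(-1)^rg[y_0,\dots,y_r]\prod_{i=1}^r(y_i-y_0)\ge0\,.$$
Thus $B(y_0)\le\tau^{-sM}/A(\tau)\le\tau^{-sM}/A(\rho)$, and we obtain:
$$\|B(x^s)\|_\rho\le\sum_{l=0}^{r-1}\gamma_l\prod_{i=1}^l(y_i+y_0)
\le B(y_0)\prod_{i=1}^r\frac{y_i+y_0}{y_i-y_0}
\le\frac{\tau^{-sM}}{A(\rho)}\prod_{i=1}^r\frac{y_i+y_0}{y_i-y_0}\,.$$
The assertion now follows from $\|PR\|_\rho\le\|PA\|_\rho\,\rho^{sM}\|B(x^s)\|_\rho$ and from the identity
$PA=\prod_{I_0}(x^2-\mu_i^2)\prod_{I_1}(x^s-\mu_i^s)$.
\end{proof}

\subsection{The main estimate}
The last two products in Lemma \ref{interpolation} are large if many roots are close to $a$. We use a bound on the
sum of the roots to find an integer $a$ for which this does not happen.

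\begin{theorem}
\label{estimate} For every integer $K\ge1$ there is an integer $m=m(K)\ge2$ with the following property. Let $W$,
$L$ and $E$ be as above, with $w\ge10c$ and $\sum\mu_i\le Kw$. If $E$ has a partial splitting of length $j<c$ and
if $\mu_{j+1}\ge m$, then:
$$\Hom(E_j,L^{\mu_{j+1}-m})=0\,.$$
\end{theorem}

\begin{proof}
We first fix the constants. Put:
$$\eta=\frac1{240K}\,,\qquad\kappa=\frac{\eta}{40K}\,,\qquad
\Lambda(x)=\log\frac{1+e^{-\kappa x}}{1-e^{-\kappa x}}\quad(x>0)\,.$$
The function $\Lambda$ decreases to zero. Choose positive integers $D$ and $T$ with:
$$\frac K\eta\,\Lambda(D)\le\frac1{20}\qquad\mbox{and}\qquad\frac{2K}T\,\Lambda(1/3)\le\frac1{20}\,,$$
and let $m$ be the maximum of $2(T+1)(2D+1)$ and $10K/\eta$.

Put $\beta=\mu_{j+1}$ and $v=w/\beta$, and suppose that there is a nonzero map $E_j\to L^{\beta-m}$. The $T$ closed
intervals of radius $D$ with centers $\beta-l(2D+1)$, for $1\le l\le T$, are disjoint and are contained in
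$[\beta/2,\beta)$. At most $2Kv$ roots are greater than or equal to $\beta/2$. Hence one of the centers, say $a$,
satisfies:
$$(^{**})\qquad\#\{i\mid |\mu_i-a|\le D\}\le2Kv/T\,.$$
Since $a\ge\beta-m$, multiplication by a section of a power of $L$ gives a nonzero map $E_j\to L^a$. Let $j'$ be
the number of indices $i$ with $\mu_i\le a$; then $j'\le j$. By Lemma \ref{extend}(1), after replacing $W$ by a
finite cover, there is a nonzero map $E_{j'}\to L^a$. Thus Proposition \ref{segre} applies to $a$ and $j'$.

We use Lemma \ref{interpolation}, again for $a$ and $j'$, with:
$$I_0=\{i\mid\mu_i\le\eta\beta\}\,,\qquad I_1=\{i\mid\eta\beta<\mu_i\le a\}\,,\qquad I_2=\{i\mid\mu_i>a\}\,,$$
$$s=\Big\lfloor\frac{\eta\beta}{10K}\Big\rfloor\,,\qquad M=\Big\lceil\frac w{2s}\Big\rceil\,.$$
From $10K/\eta\le\beta\le Kw$ we get $s\ge1$ and $2\kappa\beta\le s\le w/10$. Moreover
$|I_1|+|I_2|\le Kv/\eta$, so that $s(|I_1|+|I_2|)\le w/10$. The resulting polynomial $R$ therefore satisfies:
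$$\deg R\le c+\frac w{10}+\frac w2+s\le w\,.$$
It remains to estimate the logarithms of the factors in Lemma \ref{interpolation}. Note that
$\beta/2\le\rho<\tau\le\beta$.

(a) Since $sM\ge w/2$ and $\log(\tau/\rho)\ge1/(3\tau)$, the first factor contributes at most $-v/6$.

(b) For $0\le x\le1/2$ we have $\log\frac{1+x^2}{1-x^2}\le3x^2$. Hence the product over $I_0$ contributes at most:
$$\frac{3}{\rho^2}\sum_{i\in I_0}\mu_i^2\le\frac{12}{\beta^2}\cdot\eta\beta\cdot Kw=\frac v{20}\,.$$

(c) Let $0<\delta\le\beta$. If $i\in I_1$ and $\rho-\mu_i\ge\delta$, then
$(\mu_i/\rho)^s\le e^{-s\delta/\beta}\le e^{-\kappa\delta}$. If $i\in I_2$ and $\mu_i-\tau\ge\delta$, then
$(\tau/\mu_i)^s\le(1+\delta/\beta)^{-s}\le e^{-s\delta/(2\beta)}\le e^{-\kappa\delta}$. In both cases the index $i$
contributes at most $\Lambda(\delta)$. As the roots are integers we can always take $\delta=1/3$, and we can take
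$\delta=D$ if $|\mu_i-a|>D$. By $(^{**})$ the products over $I_1$ and $I_2$ together contribute at most:
$$\frac{2Kv}T\,\Lambda(1/3)+\frac{Kv}\eta\,\Lambda(D)\le\frac v{10}\,.$$

Altogether:
$$\log\frac{\|PR\|_\rho}{P(\rho)}\le-\frac v6+\frac v{20}+\frac v{10}<0\,.$$
This contradicts Proposition \ref{segre}.
\end{proof}

\section{Surjectivity in small codimension}
\numberwithin{theorem}{section}

In this section all varieties are subvarieties of $\pp^N$, codimensions are taken in $\pp^N$, and roots refer to
$\OO(1)$ unless another line bundle is named. We show that in small codimension the constant $m$ of Theorem
\ref{estimate} can be removed. The tool is a translation of affine space, which moves the zero locus of a section
but keeps its part at infinity fixed.

\begin{lemma}
\label{translate} Let $F$ be a vector bundle of rank at most $c$ on a variety $W\subseteq\pp^N$. Suppose that $F$
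has a nonzero section $\varphi$ which vanishes at some point. Then there is a subvariety $W'\subseteq W$ with:
$$\codim W'\le2\codim W+c\qquad\mbox{and}\qquad H^0(W',F(-1)|_{W'})\ne0\,.$$
\end{lemma}

\begin{proof}
Let $Z$ be an irreducible component of the zero locus of $\varphi$, with its reduced structure. Then
$\codim Z\le\codim W+c$. Choose points $z\in Z$ and $x\in W$ with $\varphi(x)\ne0$, and a linear form $t$ which
vanishes at neither of them. Represent the two points by vectors with $t(x)=t(z)=1$. The linear automorphism:
$$\alpha(u)=u+t(u)(z-x)$$
maps $x$ to $z$ and is the identity on the hyperplane $H=V(t)$. In particular $\alpha^{-1}(Z)\cap H=Z\cap H$ as
schemes.

Let $W'$ be an irreducible component of $W\cap\alpha^{-1}(Z)$ through $x$, with its reduced structure. Then
$\codim W'\le\codim W+\codim Z$. Since $t(x)\ne0$, the scheme $W'\cap H$ is a Cartier divisor on $W'$. It is a
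closed subscheme of $\alpha^{-1}(Z)\cap H$, hence of $Z$. Thus $\varphi$ vanishes on it, and
$\varphi|_{W'}=t\varphi'$ for a section $\varphi'$ of $F(-1)|_{W'}$. This section does not vanish at $x$.
\end{proof}

For the rest of the paper we fix an integer $K\ge1$ and put:
$$m=m(2K)\qquad\mbox{and}\qquad C=C(K)=6\cdot2^m.$$

\begin{theorem}
\label{surjective} Let $N\ge Cc$ and let $W\subseteq\pp^N$ be a variety of codimension at most $2c$. Let $E$ be a
globally generated bundle of rank $c$ on $W$ with roots $0\le\mu_1\le\dots\le\mu_c$, where $\sum\mu_i\le KN$.
Assume that $E$ has a partial splitting of length $j<c$. Let $q$ be $1$ or a power of the positive characteristic,
and let:
$$\varphi\colon E_j^{(q)}\longrightarrow\OO_W(b)$$
be a nonzero map with $b\le\mu_{j+1}$. Then $b=\mu_{j+1}$ and $\varphi$ is surjective.
\end{theorem}

\begin{proof}
Put $\beta=\mu_{j+1}$. All roots of $E_j^{(q)}$ are at least $\beta$. By Lemma \ref{zero}, on a subvariety of
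dimension at least $c$ every map $E_j^{(q)}\to\OO(b')$ with $b'<\beta$ vanishes at some point. It therefore suffices
to derive a contradiction from the assumption that $\varphi$ has a zero.

Starting with $W_0=W$ and $\varphi_0=\varphi$ we construct for $0\le l\le m$ subvarieties $W_l$ and nonzero maps
$\varphi_l$ with:
$$\codim W_l\le(3\cdot2^l-1)c\qquad\mbox{and}\qquad\varphi_l\colon E_j^{(q)}|_{W_l}\to\OO_{W_l}(b-l)\,.$$
The first condition implies that $\dim W_l\ge N/2\ge10c$. Hence $\varphi_l$ has a zero, by assumption if $l=0$ and
by the first paragraph if $l>0$. Lemma \ref{translate} then provides $W_{l+1}$ and $\varphi_{l+1}$.

If $\beta<m$, then $b-m<0$, and $\varphi_m$ contradicts Lemma \ref{extend}(2). If $\beta\ge m$, then
$b-m\le q(\beta-m)$. Put $L=\OO_{W_m}(q)$. Multiplying $\varphi_m$ by a power of a general linear form gives a
nonzero map $E_j^{(q)}|_{W_m}\to L^{\beta-m}$. The roots of $E^{(q)}$ with respect to $L$ are the $\mu_i$, and their
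sum is at most $2K\dim W_m$. This contradicts Theorem \ref{estimate}.
\end{proof}

\section{A criterion for complete intersections}

Let $X\subseteq\pp^N$ be a smooth variety of dimension $n$ and codimension $c$, and let $\bd=(d_1,\dots,d_c)$ be a
type. In this section we assume that:
$$(\dagger)\qquad n\ge Cc\qquad\mbox{and}\qquad d_1+\dots+d_c\le Kn\,,$$
and that $H_X(t)=H_\bd(t)$ for all large $t$. By Proposition \ref{normal} the globally generated bundle
$E=\NN(-1)$ has the roots $\mu_i=d_i-1$. The following lemma takes the place of \cite[Lemma 3.1]{Fe}:

\begin{lemma}
\label{step} Let $0\le j<c$ and let $Y\supseteq X$ be an integral complete intersection of type $(d_1,\dots,d_j)$
which is smooth along $X$, where $Y=\pp^N$ if $j=0$. Let $f$ be a form of degree $d=d_{j+1}$ which vanishes on $X$
but not on $Y$. Then $Y'=Y\cap V(f)$ is an integral complete intersection which is smooth along $X$.
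\end{lemma}

\begin{proof}
The differentials of the equations of $Y$ define a partial splitting of $E$ of length $j$, with
$E_j=\NN_{X/Y}(-1)$. Let $\mathcal J$ be the ideal sheaf of $X$ in $Y$. Since $Y$ is integral, there is a largest
$k\ge1$ so that $f$ is a section of $\mathcal J^k(d)$. Its class is a nonzero section $\Phi$ of:
$$(\mathcal J^k/\mathcal J^{k+1})(d)=\Sym^k(E_j^*)(d-k)\,.$$

Suppose that $k\ge2$. Locally on $X$ the section $\Phi$ is a form of degree $k$ in the fiber coordinates of $E_j$.
In characteristic zero put $q=1$. In characteristic $p$ let $q$ be the largest power of $p$ so that $\Phi$ is a
polynomial in the $q$th powers of these coordinates, that is, so that $\Phi$ lies in the subbundle
$\Sym^{k/q}\big((E_j^{(q)})^*\big)(d-k)$. In both cases we regard $\Phi$ as a form of degree $k/q$ on the fibers of
$E_j^{(q)}$. By the choice of $q$ its differential along the fibers is not identically zero. Choose a point
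$x\in X$ and a vector $u_x$ in the fiber of $E_j^{(q)}$ over $x$ at which this differential is nonzero.

The bundle $E^{(q)}$ has a global section $u$ with value $u_x$ at $x$. The image of $u$ in
$\bigoplus_{i\le j}\OO_X(q\mu_i)$ vanishes at $x$. Let $W$ be a reduced irreducible component through $x$ of the
zero locus of this image. Then $W$ has codimension at most $c+j\le2c$ in $\pp^N$, and $u|_W$ is a section of
$E_j^{(q)}|_W$. The differential of $\Phi$ along the fibers, evaluated at $u|_W$, is a map:
$$E_j^{(q)}|_W\longrightarrow\OO_W(d-k)$$
which is nonzero at $x$. Since $d-k<\mu_{j+1}$, this contradicts Theorem \ref{surjective}.

Thus $k=1$, and $\Phi$ is a nonzero map $E_j\to\OO_X(\mu_{j+1})$. By Theorem \ref{surjective} it is surjective.
This means that the differential of $f|_Y$ vanishes nowhere on $X$, so that the complete intersection $Y'$ is
smooth along $X$. Every irreducible component of $Y'$ has codimension $j+1\le n$ and therefore meets $X$. One of the
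components contains $X$, and no two of them meet at a point of $X$. Hence $Y'$ is irreducible and generically
reduced. As it is Cohen-Macaulay, it is integral.
\end{proof}

We can now prove the main result:

\begin{theorem}
\label{main} Let $X\subseteq\pp^{n+c}$ be a smooth variety of dimension $n$ over an algebraically closed field, and
let $\bd=(d_1,\dots,d_c)$ be a type with $n\ge C(K)c$ and $\sum d_i\le Kn$. Assume that $X$ has the Hilbert
polynomial of a complete intersection of type $\bd$ and that:
$$H_X(d_i)\le H_\bd(d_i)\qquad\mbox{for}\quad 1\le i\le c\,.$$
Then $X$ is a complete intersection of type $\bd$.
\end{theorem}

\begin{proof}
We show by induction on $j$ that $X$ lies in the smooth locus of an integral complete intersection $Y_j$ of type
$(d_1,\dots,d_j)$. Put $Y_0=\pp^N$, and suppose that $Y_j$ has been found for some $j<c$. The Hilbert function of
$Y_j$ depends only on its type, and a member of a regular sequence does not lie in the ideal of the preceding ones.
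Therefore:
$$H_{Y_j}(d_{j+1})>H_\bd(d_{j+1})\ge H_X(d_{j+1})\,.$$
Thus some form of degree $d_{j+1}$ vanishes on $X$ but not on $Y_j$, and Lemma \ref{step} yields $Y_{j+1}$. The
variety $Y_c$ contains $X$ and has dimension $n$, so that $X=Y_c$.
\end{proof}

\begin{corollary}
Assume $(\dagger)$. Then every smooth variety in $\pp^{n+c}$ with the Hilbert function $H_\bd$ is a complete
intersection of type $\bd$.\qed
\end{corollary}

\section{Applications}

The hypotheses of Theorem \ref{main} on the Hilbert function are inherited by flat limits. We use this to prove the
statements about families made in the introduction. There is no restriction on the characteristics of the base in
this section.

\begin{theorem}
\label{limit} Assume $(\dagger)$. Let $V$ be a discrete valuation ring and let $\XX\subseteq\pp^{n+c}_V$ be a
closed subscheme which is smooth over $V$. If the generic fiber of $\XX$ is a complete intersection of type $\bd$,
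then so is the special fiber.
\end{theorem}

\begin{proof}
Let $X$ be the geometric special fiber. It is smooth, and it is connected by Zariski's connectedness theorem. By
flatness it has the Hilbert polynomial of the generic fiber. The ideal sheaf of $\XX$ is flat over $V$ as well, so
that $h^0(\II_X(t))$ is at least as large as the corresponding number for the generic fiber. Thus
$H_X(t)\le H_\bd(t)$ for all $t$, and $X$ is a complete intersection of type $\bd$ by Theorem \ref{main}. The number
and the degrees of the minimal generators of a homogeneous ideal do not change under a field extension. Hence the
same holds over the residue field of $V$.
\end{proof}

\begin{corollary}
Assume $(\dagger)$. Let $S$ be a Noetherian scheme and let $\XX\subseteq\pp^{n+c}_S$ be a closed subscheme which is
smooth over $S$. Then the locus:
$$U_\bd(\XX)=\{s\in S\mid \XX_s \mbox{ is a complete intersection of type } \bd\}$$
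is open and closed in $S$. In particular, the smooth complete intersections of type $\bd$ form an open and closed
subset of the Hilbert scheme over $\mathbb Z$ of smooth subschemes of $\pp^{n+c}$.
\end{corollary}

\begin{proof}
We recall the argument for openness. If $s\in U_\bd(\XX)$, then $H^1(\II_{\XX_s}(t))=0$ for all $t$. By cohomology
and base change the $c$ equations of $\XX_s$ extend to forms which vanish on $\XX$ over a neighborhood of $s$. By
flatness and Nakayama's lemma these forms generate the ideal sheaf of $\XX$ along the fiber over $s$, and by
properness they generate it over a smaller neighborhood of $s$.

Every specialization in $S$ is induced by a morphism from the spectrum of a discrete valuation ring. By Theorem
\ref{limit} the open set $U_\bd(\XX)$ is stable under specialization, and so it is closed.
\end{proof}

The question of Koll\'ar and Peskine has a counterpart for limits of split vector bundles. For these Theorem
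\ref{surjective} gives:

\begin{corollary}
Let $V$ be a discrete valuation ring with algebraically closed residue field and let $\mathcal E$ be a vector
bundle of rank $c$ on $\pp^N_V$, where $N\ge C(K)c$. Suppose that:
\begin{enumerate}[\quad\rm(i)]
\item The generic fiber of $\mathcal E$ is $\bigoplus_{i=1}^c\OO(\mu_i)$, with $0\le\mu_1\le\dots\le\mu_c$ and
$\sum\mu_i\le KN$.
\item The special fiber $E$ of $\mathcal E$ is globally generated.
\end{enumerate}
Then $E\cong\bigoplus_{i=1}^c\OO(\mu_i)$.
\end{corollary}

\begin{proof}
The Chern classes of a bundle on $\pp^N$ are determined by its Hilbert polynomial, so that $E$ has the roots
$\mu_i$. Suppose that $E$ has a partial splitting of length $j<c$ and put $\beta=\mu_{j+1}$. By semicontinuity:
$$\dim\Hom(E,\OO(\beta))\ge\sum_{i\le c}h^0(\OO(\beta-\mu_i))>\sum_{i\le j}h^0(\OO(\beta-\mu_i))\,.$$
Hence some map $E\to\OO(\beta)$ is nonzero on $E_j$. By Theorem \ref{surjective} its restriction to $E_j$ is
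surjective, and we obtain a partial splitting of length $j+1$. By induction $E$ has a partial splitting of length
$c$, and this is an isomorphism.
\end{proof}

\end{document}
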